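\documentclass[a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\SU}{\mathsf{SU}}
\newcommand{\SO}{\mathsf{SO}}
\newcommand{\G}{\mathsf{G}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\F}{\mathcal{F}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\scal}{scal}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\diag}{diag}

\title{Homogeneous Einstein Manifolds in 6 Dimensions}
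\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, up to isometry and scaling, the only left-invariant Einstein metrics on $\SU(2)\times\SU(2)$ are the product of round metrics and the nearly K\"ahler metric. This settles the last open case in the classification of simply-connected homogeneous Einstein manifolds of dimension 6. The key step is a concavity argument, which shows that every such metric has a $\Z_2\times\Z_2$ symmetry. The proof uses no computer algebra.
\end{abstract}

\maketitle

\section{Introduction}

An \emph{Einstein metric} is a Riemannian metric $g$ for which $\Ric(g)=\lambda g$ holds with a constant $\lambda$. When a Lie group acts transitively by isometries, this equation becomes a finite system of algebraic equations, and in low dimensions one may hope to list all of its solutions. In this article we finish the list in dimension 6.

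The three signs of $\lambda$ lead to very different theories. A homogeneous Einstein manifold with $\lambda=0$ is flat \cite{AK}. For $\lambda<0$, Alekseevskii conjectured that the manifold is diffeomorphic to Euclidean space. This was checked up to dimension 10 in \cite{AL,Ber} and earlier works, apart from a few spaces, of which the smallest is $\mathsf{SL}_2(\C)$. B\"ohm and Lafuente then proved the conjecture in all dimensions \cite{BL23}. By \cite{BL22}, these manifolds are therefore Einstein solvmanifolds, and those of dimension 6 are listed in \cite{NN}. For $\lambda>0$ the manifold is compact, and no comparable structure theorem is known. Here the first unresolved space is the compact dual of $\mathsf{SL}_2(\C)$.

\begin{problem}[see \cite{NR,BCHL}]\label{prob}
Find all left-invariant Einstein metrics on $\SU(2)\times\SU(2)=\Sph^3\times\Sph^3$.
\end{problem}

Compact simply-connected homogeneous Einstein manifolds were classified in dimension 4 by Jensen \cite{Jen}, in dimension 5 by Alekseevsky, Dotti and Ferraris \cite{ADF}, and in dimension 7 by Nikonorov \cite{Nik}. In dimension 6, Nikonorov and Rodionov \cite{NR} reduced the classification to Problem \ref{prob}, and solved it for metrics invariant under a circle of inner automorphisms. Belgun, Cort\'es, Haupt and Lindemann \cite{BCHL} used computer algebra to treat all metrics whose stabiliser among the inner automorphisms is neither trivial nor $\Z_2$, and obtained partial results for $\Z_2$. A generic left-invariant metric has trivial stabiliser, and depends on 15 parameters modulo automorphisms.

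Let $\G=\SU(2)\times\SU(2)$, and let $\sigma,\tau$ be the $\mathfrak{su}(2)$-valued Maurer--Cartan forms of the two factors. We norm $\mathfrak{su}(2)$ so that an orthonormal basis satisfies $[X_1,X_2]=X_3$ and its cyclic permutations. Our main result is the following

\begin{maintheorem}\label{thm:A}
Up to scaling and automorphisms of $\G$, the left-invariant Einstein metrics on $\G$ are exactly
\[
g_0=|\sigma|^2+|\tau|^2,\qquad g_1=|\sigma-\tau|^2+|\tau|^2,\qquad
g_2=\tfrac59\left(|\sigma|^2+|\tau|^2+|\sigma-\tau|^2\right).
\]
The metrics $g_0$ and $g_1$ are isometric to the product of two round spheres, and $g_2$ is the nearly K\"ahler metric. In particular, there are exactly two such metrics up to isometry and scaling.
\end{maintheorem}

Combined with \cite{NR}, this gives the classification in dimension 6.

\begin{corollary}\label{cor}
A simply-connected homogeneous Einstein 6-manifold with $\lambda>0$ is homothetic to one of the following eleven spaces:
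\begin{enumerate}
\item the symmetric spaces $\Sph^6$, $\CP^3$, $\SO(5)/\SO(2)\SO(3)$, $\Sph^4\times\Sph^2$, $\CP^2\times\Sph^2$, $\Sph^3\times\Sph^3$ and $\Sph^2\times\Sph^2\times\Sph^2$, where all factors of a product have the same Einstein constant;
\item the flag manifold $\SU(3)/\mathsf{T}^2$ with its K\"ahler--Einstein metric;
\item $\CP^3$, $\SU(3)/\mathsf{T}^2$ and $\Sph^3\times\Sph^3$ with their homogeneous strictly nearly K\"ahler metrics.
\end{enumerate}
\end{corollary}

Thus the simply-connected homogeneous Einstein manifolds of dimension 6 are now known for every sign of $\lambda$, and the compact ones are known in all dimensions up to 7. Since the Einstein equation is local, Theorem \ref{thm:A} also covers $\SO(4)$ and the other groups with the same Lie algebra as $\G$.

Our method does not reach dimension 8. It depends on the presence of two complementary ideals, and so says nothing about $\SU(3)$.

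The main step towards Theorem \ref{thm:A} is to show that the Einstein equation forces a symmetry which earlier work had to assume.

\begin{maintheorem}\label{thm:B}
Every left-invariant Einstein metric on $\G$ is invariant under a group of inner automorphisms isomorphic to $\Z_2\times\Z_2$.
\end{maintheorem}

Theorem \ref{thm:A} could be deduced from Theorem \ref{thm:B} and the computer calculations of \cite{BCHL}. We give instead a direct proof in two parts. In the first, we compare the remaining equations two at a time, and show that the symmetry group contains $\SO(3)$. In the second, we solve the resulting system in three unknowns. This last step recovers a known result (see \cite{NR,CNN}).

To prove Theorem \ref{thm:B}, we describe a metric by the three principal angles between the two ideals, together with two positive definite $3\times3$ matrices which encode their brackets. The scalar curvature is quadratic in these matrices, and negative definite in their off-diagonal entries. The volume contributes a term of the opposite sign. Passing to the quotient by either ideal yields a lower bound for the matrices, which makes the volume term too small to compete. The off-diagonal entries must then vanish.

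We use the variational description of homogeneous Einstein metrics, as do \cite{NR,BCHL}; see \cite{WZ,BWZ} for the general theory and \cite{BK} for existence results in low dimensions. The encoding of a three-dimensional bracket by a symmetric matrix is due to Milnor \cite{Mil}. A singular value decomposition with respect to the two factors was used by Butruille \cite{But} to classify the left-invariant nearly K\"ahler structures on $\G$.

We collect the necessary curvature formulas in \S2 and prove Theorem \ref{thm:B} in \S3. We solve the reduced equations in \S4, and deduce Theorem \ref{thm:A} and Corollary \ref{cor} in \S5.

\section{Preliminaries}

We identify left-invariant metrics with inner products on the Lie algebra, and write $\g=\g_1\oplus\g_2$ for the decomposition of the Lie algebra of $\G$ into its two ideals. In \S2 and \S3, $(i,j,k)$ always denotes a cyclic permutation of $(1,2,3)$, so that $j$ and $k$ are determined by $i$. Matrices carry the Hilbert--Schmidt norm.

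Consider a unimodular Lie algebra with an inner product $g$, an orthonormal basis $\{E_a\}$ and Killing form $B$. Denote by $S(\ad X)$ the symmetric part of $\ad X$, so that $|S(\ad X)|^2=\frac12|\ad X|^2+\frac12B(X,X)$. By \cite[7.38, 7.39]{Bes},
\begin{align}
\Ric(X,X)&=\tfrac14\sum_{a,b}g([E_a,E_b],X)^2-|S(\ad X)|^2,\label{eq:ric}\\
\scal(g)&=-\tfrac14\sum_{a,b}|[E_a,E_b]|^2-\tfrac12\sum_aB(E_a,E_a).\label{eq:scal}
\end{align}

A left-invariant Einstein metric on $\G$ has $\lambda>0$. Indeed, $\lambda<0$ is excluded by Bochner's theorem, and $\lambda=0$ would make the compact simply-connected manifold $\G$ flat \cite{AK}. We may therefore normalise so that $\Ric(g)=\frac12g$. Let $v(g)$ be the ratio of the volume of $g$ to that of $g_0$, and set
\[
\F(g)=\scal(g)+\log v(g).
\]
The derivative of $\scal$ in the direction $h$ is $-\langle\Ric(g),h\rangle$ plus a divergence \cite[1.174]{Bes}. For left-invariant $g$ and $h$ this divergence is constant, and hence zero since $\G$ is compact. It follows that
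\begin{equation}\label{eq:var}
\mathrm{d}\F_g(h)=-\left\langle\Ric(g)-\tfrac12g,\,h\right\rangle.
\end{equation}

Next, let $e_1,e_2,e_3$ be a basis of $\mathfrak{su}(2)$. Its \emph{structure matrix} $N$ is defined by
\[
[e_j,e_k]=\sum_lN_{il}\,e_l.
\]
By \cite[\S4]{Mil}, $N$ is symmetric and definite, and it is positive definite for exactly one orientation, which we call positive. Rotating the basis conjugates $N$ by the rotation. If $N=\diag(n_1,n_2,n_3)$, then $B(e_i,e_i)=-2n_jn_k$. In this case \eqref{eq:ric} shows that the metric making the basis orthonormal satisfies
\begin{equation}\label{eq:milnor}
\Ric(e_i,e_i)=\tfrac12\left(n_i^2-(n_j-n_k)^2\right).
\end{equation}
For a general structure matrix we obtain
\begin{equation}\label{eq:killing}
\sum_iB(e_i,e_i)=-2s_2(N),\qquad\text{where } s_2(N)=\sum_i\left(N_{jj}N_{kk}-N_{jk}^2\right),
\end{equation}
since both sides are invariant under rotations of the basis.

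Finally, Corollary \ref{cor} relies on the following

\begin{theorem}[\cite{NR}]\label{thm:NR}
A compact simply-connected homogeneous Einstein 6-manifold is homothetic to a symmetric space, to $\CP^3$ with its nearly K\"ahler metric, to $\SU(3)/\mathsf{T}^2$ with its K\"ahler--Einstein or nearly K\"ahler metric, or to $\G$ with a left-invariant Einstein metric.
\end{theorem}

\section{Proof of Theorem \ref{thm:B}}

We begin by parametrising the left-invariant metrics on $\G$. Let $N,M$ be positive definite symmetric $3\times3$ matrices, and let $c=(c_1,c_2,c_3)\in(-1,1)^3$. Throughout, we write
\[
w_i=\frac1{1-c_i^2},\qquad t_i=w_i-1=c_i^2w_i.
\]
Let $\{X_a\}$ be the standard basis of $\g_1$, and put
\[
e_i=\sum_aA_{ia}X_a,\qquad A=(\det N)^{1/2}N^{-1/2}.
\]
Then $\det A=\det N$, and the structure matrix of $\{e_i\}$ is $(\det A)A^{-2}=N$. In the same way we obtain a basis $\{f_i\}$ of $\g_2$ with structure matrix $M$. Define $g_{N,M,c}$ to be the inner product for which the three planes $\operatorname{span}\{e_i,f_i\}$ are mutually orthogonal, and
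\begin{equation}\label{eq:gram}
|e_i|^2=|f_i|^2=w_i,\qquad \langle e_i,f_i\rangle=-c_iw_i.
\end{equation}
Equivalently, the dual basis $\{e^i,f^i\}$ of $\g^*$ satisfies
\begin{equation}\label{eq:dual}
\langle e^a,e^b\rangle=\langle f^a,f^b\rangle=\delta_{ab},\qquad\langle e^a,f^b\rangle=c_a\delta_{ab}.
\end{equation}
This inner product depends smoothly on $(N,M,c)$.

\begin{lemma}\label{lem:normal}
Every inner product on $\g$ is mapped to some $g_{N,M,c}$ by an automorphism of $\g$.
\end{lemma}

\begin{proof}
The dual inner product makes $\g_1^*$ and $\g_2^*$ into oriented Euclidean subspaces of $\g^*$, and restricts to a bilinear pairing between them. By the singular value decomposition, there are positively oriented orthonormal bases $\{e^i\}$ and $\{f^i\}$ in which this pairing is diagonal, with entries $c_i$ of either sign. Since $\g_1^*\cap\g_2^*=0$, we have $|c_i|<1$. The dual bases of $\g_1$ and $\g_2$ have positive definite structure matrices $N$ and $M$. The linear map sending them to the bases constructed above preserves the structure constants, so it is an automorphism. It is also an isometry onto $g_{N,M,c}$, by \eqref{eq:dual}.
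\end{proof}

\begin{lemma}\label{lem:F}
At $g_{N,M,c}$ we have
\begin{align*}
\scal&=s_2(N)+s_2(M)-\tfrac12\sum_{i,l}w_l\left(N_{il}^2+M_{il}^2-2c_jc_kc_l\,N_{il}M_{il}\right),\\
\log v&=-\log\det N-\log\det M+\tfrac12\sum_i\log w_i.
\end{align*}
\end{lemma}

\begin{proof}
We evaluate \eqref{eq:scal} in the basis $\{e_i,f_i\}$, contracting indices with the inverse Gram matrix \eqref{eq:dual}. The two ideals commute, so
\begin{align*}
\sum_{a,b}|[E_a,E_b]|^2&=2\sum_i\left(|[e_j,e_k]|^2+|[f_j,f_k]|^2+2c_jc_k\langle[e_j,e_k],[f_j,f_k]\rangle\right)\\
&=2\sum_{i,l}w_l\left(N_{il}^2+M_{il}^2-2c_jc_kc_l\,N_{il}M_{il}\right),
\end{align*}
by \eqref{eq:gram}. Since $B(\g_1,\g_2)=0$, equation \eqref{eq:killing} gives $\sum_aB(E_a,E_a)=-2s_2(N)-2s_2(M)$. This proves the first formula.

The Gram determinant of $e_i,f_i$ is $w_i^2(1-c_i^2)=w_i$. The change of basis from the standard basis of $\g$ to $\{e_i,f_i\}$ has determinant $\det N\det M$. The second formula follows.
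\end{proof}

The next lemma contains the a priori bound on which the rest of the article depends. The inequality between Ricci curvatures in its proof is O'Neill's formula for a submersion with minimal fibres, which we derive directly.

\begin{lemma}\label{lem:bound}
If $g=g_{N,M,c}$ satisfies $\Ric(g)=\frac12g$, then all eigenvalues of $N$ and $M$ are at least 1.
\end{lemma}

\begin{proof}
Identify $\g/\g_2$ with $\g_2^\perp$, and let $\overline g$ be the induced inner product on this quotient Lie algebra. The dual of $\overline g$ is the restriction of the dual of $g$ to $\g_1^*$. Hence, by \eqref{eq:dual}, the images of $e_1,e_2,e_3$ form a $\overline g$-orthonormal basis, with structure matrix $N$.

Let $X\in\g_2^\perp$, and apply \eqref{eq:ric} in an orthonormal basis adapted to $\g=\g_2^\perp\oplus\g_2$. Since $\g_2$ is an ideal, only pairs $E_a,E_b\in\g_2^\perp$ contribute to the first sum. This sum is therefore the same for $g$ and $\overline g$. Moreover, the adjoint action of $X$ on the quotient is the $\g_2^\perp$-diagonal block of $\ad X$, so its symmetric part has norm at most $|S(\ad X)|$. It follows that
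\[
\Ric(\overline g)(X,X)\geq\Ric(g)(X,X)=\tfrac12|X|^2.
\]
By \eqref{eq:milnor}, the eigenvalues of $N$ satisfy $n_i^2\geq1+(n_j-n_k)^2\geq1$. The same argument applies to $M$.
\end{proof}

\begin{proposition}\label{prop:diag}
If $g=g_{N,M,c}$ satisfies $\Ric(g)=\frac12g$, then $N$ and $M$ are diagonal.
\end{proposition}

\begin{proof}
Write $N=N_0+N'$ and $M=M_0+M'$, where $N_0,M_0$ are diagonal and $N',M'$ have zero diagonal. Consider the curve of metrics $g_s$ given by $(N_0+sN',M_0+sM',c)$ for $s$ near 1. By Lemma \ref{lem:F}, $\scal(g_s)$ is a constant plus $s^2Q$, where
\[
Q=-\sum_i\left[2\left(N_{jk}^2+M_{jk}^2\right)+\tfrac12(t_j+t_k)\left(N_{jk}^2+M_{jk}^2-2c_iN_{jk}M_{jk}\right)\right].
\]
Here we used $w_j+w_k=2+t_j+t_k$ and $c_j^2w_j+c_k^2w_k=t_j+t_k$. As $|c_i|<1$, the second summand in the bracket is non-negative. Hence
\begin{equation}\label{eq:Q}
Q\leq-|N'|^2-|M'|^2.
\end{equation}
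By \eqref{eq:var}, the derivative of $\F(g_s)$ vanishes at $s=1$. That is,
\begin{equation}\label{eq:crit}
0=2Q-\tr(N^{-1}N')-\tr(M^{-1}M').
\end{equation}

Lemma \ref{lem:bound} gives $N\geq I$, and so also $N_0\geq I$. Thus $N^{-1}$ and $N_0^{-1}$ have operator norm at most 1. Since $\tr(N_0^{-1}N')=0$ and $N_0^{-1}-N^{-1}=N_0^{-1}N'N^{-1}$, the Cauchy--Schwarz inequality yields
\[
-\tr(N^{-1}N')=\tr\left(N_0^{-1}N'N^{-1}N'\right)\leq|N_0^{-1}N'|\,|N^{-1}N'|\leq|N'|^2.
\]
The same holds for $M$. Inserting these bounds and \eqref{eq:Q} into \eqref{eq:crit}, we obtain $0\leq-|N'|^2-|M'|^2$. Hence $N'=M'=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
After scaling and applying an automorphism, Lemma \ref{lem:normal} and Proposition \ref{prop:diag} allow us to assume that the metric is $g_{N,M,c}$ with $N$ and $M$ diagonal. For signs $\varepsilon_i=\pm1$ with $\varepsilon_1\varepsilon_2\varepsilon_3=1$, the map $e_i\mapsto\varepsilon_ie_i$, $f_i\mapsto\varepsilon_if_i$ is then an isometric automorphism. These four maps preserve each ideal. They are inner, because every automorphism of $\mathfrak{su}(2)$ is inner.
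\end{proof}

\section{Classification of diagonal solutions}

In this section $g=g_{N,M,c}$ satisfies $\Ric(g)=\frac12g$, with $N=\diag(n_1,n_2,n_3)$ and $M=\diag(m_1,m_2,m_3)$. All formulas below are symmetric in the three indices, so $(i,j,k)$ may now be any permutation of $(1,2,3)$. We view the unknowns as vectors in $\R^2$ with the standard dot product, and set
\[
u_i=\begin{bmatrix}n_i\\m_i\end{bmatrix},\qquad u_i^{-1}=\begin{bmatrix}1/n_i\\1/m_i\end{bmatrix},\qquad
\gamma=c_1c_2c_3,\qquad\Gamma=\begin{bmatrix}1&-\gamma\\-\gamma&1\end{bmatrix},
\]
\[
Z_i=u_j\cdot u_k,\qquad L=\sum_lw_ln_lm_l.
\]
By Lemma \ref{lem:bound}, we have
\begin{equation}\label{eq:lower}
n_i\geq1,\qquad m_i\geq1,\qquad Z_i\geq2.
\end{equation}
On diagonal matrices, Lemma \ref{lem:F} reads
\[
\F=\sum_i\left(Z_i-\tfrac12w_i\,u_i\cdot\Gamma u_i-\log(n_im_i)+\tfrac12\log w_i\right).
\]
The derivatives in $n_i$ and $m_i$ vanish if and only if
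\begin{equation}\label{eq:u}
u_j+u_k=u_i^{-1}+w_i\Gamma u_i.
\end{equation}
Taking the dot product with $u_i$ gives
\begin{equation}\label{eq:dot}
Z_j+Z_k=2+w_i\,u_i\cdot\Gamma u_i.
\end{equation}
Since $\partial w_i/\partial c_i=2c_iw_i^2$, the derivative of $\F$ in $c_i$ is $-c_iw_i^2\,u_i\cdot\Gamma u_i+c_jc_kL+c_iw_i$. By \eqref{eq:dot}, it vanishes if and only if
\begin{equation}\label{eq:c}
c_iw_i\,(Z_j+Z_k-3)=c_jc_kL.
\end{equation}
Multiplying by $c_i$, we obtain
\begin{equation}\label{eq:t}
t_i\,(Z_j+Z_k-3)=\gamma L.
\end{equation}

By \eqref{eq:lower}, $Z_j+Z_k-3\geq1$. So \eqref{eq:t} shows that either $c=0$ or $\gamma>0$. Changing the signs of two of the $f_i$ is an automorphism, which changes the signs of the corresponding $c_i$. After relabelling, we may thus assume that
\begin{equation}\label{eq:order}
c=0\qquad\text{or}\qquad1>c_1\geq c_2\geq c_3>0.
\end{equation}

\begin{proposition}\label{prop:list}
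Under the assumption \eqref{eq:order}, we have $N=nI$, $M=mI$ and $c_1=c_2=c_3$, where $(n^2,m^2,c_1)$ is one of
\[
(1,1,0),\qquad\left(2,1,\tfrac1{\sqrt2}\right),\qquad\left(1,2,\tfrac1{\sqrt2}\right),\qquad\left(\tfrac65,\tfrac65,\tfrac12\right).
\]
\end{proposition}

The proof occupies the rest of this section. It rests on the following comparison between the equations for two indices. Define
\[
\Theta_k=Z_k-3+\frac{Z_i+Z_j}{w_i+w_j}.
\]

\begin{lemma}\label{lem:compare}
If $w_i=w_j$, then $u_i=u_j$. If $\Theta_k>0$, then $w_i=w_j$.
\end{lemma}

\begin{proof}
We may assume that $\eta:=w_i-w_j\geq0$. Put
\[
\delta=u_i-u_j,\qquad\overline u=\tfrac12(u_i+u_j),\qquad\overline w=\tfrac12(w_i+w_j),
\]
\[
D=\diag\left(1-\frac1{n_in_j},\,1-\frac1{m_im_j}\right).
\]
The entries of $D$ are non-negative by \eqref{eq:lower}. Subtracting the equations \eqref{eq:u} for $i$ and $j$, we find
\[
(D+\overline w\,\Gamma)\,\delta=-\eta\,\Gamma\overline u.
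\]
Since $0\leq\gamma<1$, the $2\times2$ matrix $K=D+\overline w\,\Gamma$ is positive definite, with non-positive off-diagonal entries. Hence it is invertible, and the entries of $K^{-1}$ are non-negative. In particular, $\eta=0$ implies $\delta=0$, which is the first claim.

Writing $\overline w\,\Gamma=K-D$, we obtain the componentwise inequality
\begin{equation}\label{eq:delta}
\delta=-\frac\eta{\overline w}\left(\overline u-K^{-1}D\overline u\right)\geq-\frac\eta{\overline w}\,\overline u.
\end{equation}
Now subtract the equations \eqref{eq:t} for $i$ and $j$. We have $t_i-t_j=\eta$ and $\frac12(t_i+t_j)=\overline w-1\geq0$. Also $Z_j-Z_i=u_k\cdot\delta$ and $\frac12(Z_i+Z_j)=u_k\cdot\overline u$. Using \eqref{eq:delta} and the positivity of the entries of $u_k$, we get
\begin{align*}
0&=\eta\,(Z_k-3+u_k\cdot\overline u)+(\overline w-1)\,u_k\cdot\delta\\
&\geq\eta\left(Z_k-3+\frac{u_k\cdot\overline u}{\overline w}\right)=\eta\,\Theta_k.
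\end{align*}
Thus $\Theta_k>0$ forces $\eta=0$.
\end{proof}

\subsection{The case $c=0$}
Here all $w_i$ equal 1, so $u_1=u_2=u_3$ by Lemma \ref{lem:compare}. Equation \eqref{eq:u} becomes $u_1=u_1^{-1}$, and hence $N=M=I$. From now on we assume that $c_1\geq c_2\geq c_3>0$.

\subsection{The equality $c_2=c_3$}
We have $t_1\geq t_2\geq t_3>0$, so \eqref{eq:t} gives $Z_2+Z_3\leq Z_1+Z_3\leq Z_1+Z_2$. That is,
\begin{equation}\label{eq:Zorder}
Z_1\geq Z_2\geq Z_3.
\end{equation}
By \eqref{eq:lower}, $L\geq3w_3$. So \eqref{eq:c} with $i=3$ yields
\[
2Z_1-3\geq Z_1+Z_2-3=\frac{c_1c_2L}{c_3w_3}\geq3c_1.
\]
Moreover, $Z_2+Z_3\geq4$ and $w_2+w_3\leq2w_1$. Therefore,
\[
\Theta_1\geq-\tfrac32(1-c_1)+2(1-c_1^2)=(1-c_1)\left(\tfrac12+2c_1\right)>0.
\]
By Lemma \ref{lem:compare}, $c_2=c_3$ and $u_2=u_3$.

\subsection{The equality $c_1=c_2$}
Write $W=w_1$, $w=w_2=w_3$ and $Z=Z_2=Z_3$. Then $W\geq w$, and $Z_1=|u_2|^2\geq Z$ by \eqref{eq:Zorder}. We also have
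\[
\gamma=c_1\left(1-\frac1w\right),\qquad1-c_1\geq\frac{1-c_1^2}2=\frac1{2W}.
\]
We derive two lower bounds for $Z$ from \eqref{eq:dot} and the inequality $u\cdot\Gamma u\geq(1-\gamma)|u|^2$.

For $i=1$, since $|u_1|^2\geq2$ and $\gamma\leq(1-\frac1{2W})(1-\frac1w)$, we get
\begin{equation}\label{eq:Z1}
Z\geq1+W(1-\gamma)\geq\frac32+\frac{2W-1}{2w}.
\end{equation}
For $i=2$, we get $Z_1+Z\geq2+w(1-\gamma)Z_1$. As $w(1-\gamma)-1=(w-1)(1-c_1)$, this gives
\[
Z\geq2+(w-1)(1-c_1)Z_1\geq2+\frac{w-1}{2W}\,Z,
\]
and hence
\begin{equation}\label{eq:Z2}
Z\geq\frac{4W}{2W-w+1}.
\end{equation}

We claim that $\Theta_3>0$. If $2W-1\geq3w$, then $Z\geq3$ by \eqref{eq:Z1}, and the claim is clear. If $2W-1<3w$, then $Z_1\geq Z$ and \eqref{eq:Z2} give
\begin{align*}
\Theta_3&\geq Z\,\frac{W+w+2}{W+w}-3
\geq\frac{4W(W+w+2)-3(2W-w+1)(W+w)}{(2W-w+1)(W+w)}\\
&=\frac{(3w-2W+1)(W+w)+4(W-w)}{(2W-w+1)(W+w)}>0.
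\end{align*}
By Lemma \ref{lem:compare}, $c_1=c_2$ and $u_1=u_2$.

\subsection{The remaining equations}
We now have $N=nI$, $M=mI$, $w_i=w$ and $c_i=\kappa$ for all $i$, with $0<\kappa<1$ and $w=(1-\kappa^2)^{-1}$. Equations \eqref{eq:u} and \eqref{eq:c} are equivalent to
\begin{gather}
(2-w)n^2+w\kappa^3nm=1=(2-w)m^2+w\kappa^3nm,\label{eq:iso1}\\
2(n^2+m^2)-3=3\kappa\,nm.\label{eq:iso2}
\end{gather}
By \eqref{eq:iso1}, either $w=2$ or $n=m$.

If $w=2$, then $\kappa=1/\sqrt2$, and \eqref{eq:iso1} gives $nm=\sqrt2$. Then \eqref{eq:iso2} gives $n^2+m^2=3$, so $\{n^2,m^2\}=\{1,2\}$.

If $n=m$, then \eqref{eq:iso1} and \eqref{eq:iso2} become
\[
\frac1{n^2}=2-\frac{1-\kappa^3}{1-\kappa^2}=\frac{1+\kappa-\kappa^2}{1+\kappa},\qquad\frac3{n^2}=4-3\kappa.
\]
Eliminating $n$ gives $3+3\kappa-3\kappa^2=4+\kappa-3\kappa^2$. Thus $\kappa=\frac12$ and $n^2=\frac65$. This completes the proof of Proposition \ref{prop:list}. \qed

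\section{Proof of Theorem \ref{thm:A}}

It remains to identify the solutions found in \S4, and to check that they are Einstein.

\begin{proof}[Proof of Theorem \ref{thm:A}]
Let $g$ be a left-invariant Einstein metric on $\G$, scaled so that $\Ric(g)=\frac12g$. By Lemma \ref{lem:normal} and Propositions \ref{prop:diag} and \ref{prop:list}, an automorphism carries $g$ to $g_{nI,mI,(\kappa,\kappa,\kappa)}$, where $(n^2,m^2,\kappa)$ is one of the four triples in Proposition \ref{prop:list}.

For $N=nI$ we have $e_i=nX_i$, so the components of $\sigma$ are $\sigma^i=ne^i$. Likewise, $\tau^i=mf^i$. By \eqref{eq:dual}, the Gram matrix of the covectors $\sigma^i,\tau^i$ is
\[
P=\begin{bmatrix}n^2&\kappa nm\\\kappa nm&m^2\end{bmatrix},
\]
and the metric is the quadratic form in $(\sigma,\tau)$ with matrix $P^{-1}$. For the four triples, $P^{-1}$ equals
\[
\begin{bmatrix}1&0\\0&1\end{bmatrix},\qquad
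\begin{bmatrix}1&-1\\-1&2\end{bmatrix},\qquad
\begin{bmatrix}2&-1\\-1&1\end{bmatrix},\qquad
\frac59\begin{bmatrix}2&-1\\-1&2\end{bmatrix}.
\]
These are $g_0$, $g_1$, the image of $g_1$ under the exchange of the two factors, and $g_2$.

Conversely, the metrics $g_{nI,mI,(\kappa,\kappa,\kappa)}$ form the three-dimensional manifold of all inner products invariant under the diagonal adjoint action of $\SU(2)$, with $(n,m,\kappa)$ as coordinates. The four triples solve \eqref{eq:u} and \eqref{eq:c}, so they are critical points of $\F$ on this manifold. At each of them, $h=\Ric(g)-\frac12g$ is also invariant, and so is tangent to the manifold. Then \eqref{eq:var} gives $|h|^2=0$.

The metric $g_0$ is a product of two round spheres of radius 2. The diffeomorphism $(x,y)\mapsto(xy^{-1},y)$ of $\G$ pulls $\sigma$ back to $\Ad_y(\sigma-\tau)$ and preserves $\tau$, so it is an isometry from $g_1$ to $g_0$. The metric $g_2$ is a multiple of $|\sigma|^2+|\tau|^2-\frac13|\sigma+\tau|^2$. This is the standard metric on $\SU(2)^3/\Delta\SU(2)$, which is nearly K\"ahler \cite{But}. Finally, $g_0$ and $g_2$ have the same Einstein constant, while $v(g_2)=(25/27)^{3/2}\neq1=v(g_0)$. Hence they are not homothetic.
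\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
The manifold is compact by the Bonnet--Myers theorem, so Theorem \ref{thm:NR} applies. The last case of that theorem is resolved by Theorem \ref{thm:A}. The spaces in (1) are the simply-connected symmetric spaces of compact type in dimension 6 (see \cite[Chapter 7]{Bes}).
\end{proof}

\begin{thebibliography}{BCHL}

\bibitem[ADF]{ADF} D.~Alekseevsky, I.~Dotti and C.~Ferraris, \emph{Homogeneous Ricci positive 5-manifolds}, Pacific J. Math. \textbf{175} (1996), 1--12.

\bibitem[AK]{AK} D.~V. Alekseevskii and B.~N. Kimel'fel'd, \emph{Structure of homogeneous Riemannian spaces with zero Ricci curvature}, Funct. Anal. Appl. \textbf{9} (1975), 97--102.

\bibitem[AL]{AL} R.~M. Arroyo and R.~A. Lafuente, \emph{The Alekseevskii conjecture in low dimensions}, Math. Ann. \textbf{367} (2017), 283--309.

\bibitem[BCHL]{BCHL} F.~Belgun, V.~Cort\'es, A.~S. Haupt and D.~Lindemann, \emph{Left-invariant Einstein metrics on $S^3\times S^3$}, J. Geom. Phys. \textbf{128} (2018), 128--139.

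\bibitem[Ber]{Ber} R.~Berichon, \emph{The Alekseevskii conjecture in 9 and 10 dimensions}, Differential Geom. Appl. \textbf{78} (2021).

\bibitem[Bes]{Bes} A.~L. Besse, \emph{Einstein manifolds}, Springer, Berlin, 1987.

\bibitem[BK]{BK} C.~B\"ohm and M.~M. Kerr, \emph{Low-dimensional homogeneous Einstein manifolds}, Trans. Amer. Math. Soc. \textbf{358} (2006), 1455--1468.

\bibitem[BL22]{BL22} C.~B\"ohm and R.~A. Lafuente, \emph{Homogeneous Einstein metrics on Euclidean spaces are Einstein solvmanifolds}, Geom. Topol. \textbf{26} (2022), 899--936.

\bibitem[BL23]{BL23} C.~B\"ohm and R.~A. Lafuente, \emph{Non-compact Einstein manifolds with symmetry}, J. Amer. Math. Soc. \textbf{36} (2023), 591--651.

\bibitem[BWZ]{BWZ} C.~B\"ohm, M.~Wang and W.~Ziller, \emph{A variational approach for compact homogeneous Einstein manifolds}, Geom. Funct. Anal. \textbf{14} (2004), 681--733.

\bibitem[But]{But} J.-B. Butruille, \emph{Classification des vari\'et\'es approximativement k\"ahleriennes homog\`enes}, Ann. Global Anal. Geom. \textbf{27} (2005), 201--225.

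\bibitem[CNN]{CNN} Z.~Chen, Yu.~G. Nikonorov and Yu.~V. Nikonorova, \emph{Invariant Einstein metrics on Ledger--Obata spaces}, Differential Geom. Appl. \textbf{50} (2017), 71--87.

\bibitem[Jen]{Jen} G.~R. Jensen, \emph{Homogeneous Einstein spaces of dimension four}, J. Differential Geom. \textbf{3} (1969), 309--349.

\bibitem[Mil]{Mil} J.~Milnor, \emph{Curvatures of left invariant metrics on Lie groups}, Adv. Math. \textbf{21} (1976), 293--329.

\bibitem[NN]{NN} E.~V. Nikitenko and Yu.~G. Nikonorov, \emph{Six-dimensional Einstein solvmanifolds}, Siberian Adv. Math. \textbf{16} (2006), 66--112.

\bibitem[Nik]{Nik} Yu.~G. Nikonorov, \emph{Compact homogeneous Einstein 7-manifolds}, Geom. Dedicata \textbf{109} (2004), 7--30.

\bibitem[NR]{NR} Yu.~G. Nikonorov and E.~D. Rodionov, \emph{Compact homogeneous Einstein 6-manifolds}, Differential Geom. Appl. \textbf{19} (2003), 369--378.

\bibitem[WZ]{WZ} M.~Wang and W.~Ziller, \emph{Existence and non-existence of homogeneous Einstein metrics}, Invent. Math. \textbf{84} (1986), 177--194.

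\end{thebibliography}

\end{document}
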